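\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\tO}{\tilde O}
\newcommand{\bd}{\partial}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cost}{\mathrm{cost}}

\title{Fully Dynamic Exact Minimum Cut in\\ Polylogarithmic Worst-Case Time per Operation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How fast can the minimum cut of a graph be maintained under edge insertions and deletions? The best known worst-case update times for exact answers are $\tO(n^{12/13})$ in simple graphs and $\tO(n^{3/2})$ in multigraphs. Subpolynomial time is known when the answer may be approximate or the cut is small.

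We give a randomized algorithm that maintains an \emph{exact} minimum cut of an unweighted multigraph in \emph{polylogarithmic worst-case} time per update, whatever the size of the cut. We reduce the problem to the two-edge cuts of a slowly changing graph. We then show that these cuts have a canonical decomposition in which every update changes only $O(\log n)$ pieces, and that the changes can be found quickly.
\end{abstract}

\section{Introduction}

A minimum cut of a static graph can be computed in nearly linear time~\cite{Kar00}. Under edge insertions alone, it can be maintained in simple graphs in polylogarithmic amortized time~\cite{GHT18}. The fully dynamic problem, in which edges are also deleted, has been much harder, although no polynomial lower bound is known for it. El-Hayek, Henzinger and Li~\cite{EHL25} highlight its complexity, and in particular the absence of a polylogarithmic algorithm, as an open question.

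Let $n$ be the number of vertices and $\lambda$ the size of the minimum cut. Thorup~\cite{Tho07} obtained $\tO(\sqrt n)$ worst-case update time, both for polylogarithmic $\lambda$ and for a $(1+o(1))$-approximation. Jin, Sun and Thorup~\cite{JST24} obtained $n^{o(1)}$ worst-case time for $\lambda=(\log n)^{o(1)}$. El-Hayek, Henzinger and Li obtained $n^{o(1)}$ amortized time for a $(1+o(1))$-approximation~\cite{EHL25}, and later, deterministically, for exact answers when $\lambda\le 2^{\log^{3/4-c}n}$ for a constant $c>0$~\cite{EHL26}. For exact answers and arbitrary $\lambda$ in simple graphs, Goranci et al.~\cite{GHN23} achieved $\tO(n)$ worst-case time. Kenneth-Mordoch and Krauthgamer~\cite{KK26} improved this to $\tO(n^{12/13})$ and gave a deterministic $\tO(n^{3/2})$ bound for multigraphs. Polylogarithmic worst-case time was very recently obtained for minimum spanning forests and $2$-edge connectivity by Meierhans, Probst Gutenberg and Yeh~\cite{MPY26}.

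This paper settles the randomized complexity of the problem up to logarithmic factors. Our algorithm is exact, works for all $\lambda$ and with parallel edges, and spends polylogarithmic time on every single update. It therefore also handles integer weights that change by $\pm1$. Arbitrary weight changes are a different matter: under the Online Matrix-Vector conjecture they require polynomial time, by a result of Nanongkai and Saranurak (see~\cite{GHT18}). The exponent of our logarithm is large, and we do not optimize it.

\medskip\noindent\textbf{Technical contribution.}
We outline the algorithm and the origin of its ingredients.

\emph{Master algorithm:} As in~\cite{EHL25}, we run one instance for each guess $\sigma$ of $\lambda$. An instance maintains graphs $B$, called \emph{backbones}. Each consists of a spanning tree from a greedy tree packing~\cite{Kar00,TK00} and a sample of the input graph $G$ at rate $\Theta(1/\sigma)$. If the guess is right, then with constant probability a minimum cut of $G$ has at most two edges in some backbone. A cut with few edges in $B$ has only $\tO(\sigma)$ edges in $G$. An update changes $B$ with probability $\tO(1/\sigma)$, so we may spend $\tO(\sigma)$ time when it does. A queueing argument of Bernstein, Forster and Henzinger~\cite{BFH21} turns a bound on the expected time of each update into a worst-case bound.

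\emph{The algorithm for one backbone:} We must maintain the smallest value in $G$ of a cut with at most two edges in $B$. There are three difficulties.

(1) One update can create or destroy $\Omega(n^2)$ such cuts. We call a minimal vertex set with two boundary edges a \emph{bead}, and we store a bead only if it is much smaller than the beads around it. This resembles a heavy-light decomposition~\cite{ST83} of the cactus of two-edge cuts~\cite{DKL76}. We prove that an update changes only $O(\log n)$ stored beads. Stored beads link the edges of $B$ into \emph{wires}, and a class of edges that pairwise form cuts consists of at most eight wires.

(2) Two wires span quadratically many cuts, and we need the exact minimum after every update of $G$. The values form a Monge matrix, as in static algorithms~\cite{MN20,GMW21}. We maintain its minimum through the greedy basis of a scheduling matroid, in the spirit of algorithms for convex bipartite matching~\cite{DS84,BGHK07}. To decide which pairs of wires to track, we delete random edges of $B$ so that two-edge cuts become bridges, and decompose the result into wires again.

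(3) The changed beads must be found without amortization. This reduces to finding, in a changing spanning tree, the edges covered by at most one non-tree edge. We use a hierarchy in which edges that lose their certificate are deferred to all later levels, an idea from~\cite{MP26,MPY26}. There the certificates come from expanders. Ours are sparse connectivity certificates~\cite{NI92} of constantly many auxiliary graphs, and they also distinguish one covering edge from two.

Together these give our result.

\begin{theorem}\label{thm:main}
Let $G$ be an unweighted multigraph on $n$ vertices that undergoes polynomially many edge insertions and deletions and never has more than $m=n^{O(1)}$ edges. After $\tO(n+m)$ expected preprocessing time, a randomized algorithm processes each update in $\log^{O(1)}n$ worst-case time and, with high probability, reports the exact size of a minimum cut after every update. The smaller side $S$ of such a cut can be listed in $\tO(|S|)$ time. The updates may depend on the reported sizes.
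\end{theorem}

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the tools. Section~\ref{sec:beads} introduces beads and wires and maintains them. Section~\ref{sec:pairs} handles the cuts inside a wire and between two given wires. Section~\ref{sec:dynamic} gives the algorithm for one backbone, and Section~\ref{sec:master} proves Theorem~\ref{thm:main}. Section~\ref{sec:load} constructs the data structure for covered tree edges.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Problem Definition.}
Graphs are undirected multigraphs on a fixed set $V$ of $n$ vertices, unless stated otherwise. Edges have distinct identifiers. A \emph{cut} is a set $\emptyset\ne S\subsetneq V$, and we identify it with its complement when convenient. We write $\bd_FS$ for the set of edges of a graph $F$ with exactly one endpoint in $S$. Note that $\bd_F(S\sd S')=\bd_FS\sd\bd_FS'$, and that in a connected graph a cut is determined by its boundary. We wish to maintain $\lambda=\min_S|\bd_GS|$. Until the end of Section~\ref{sec:master} the update sequence is fixed in advance.

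\paragraph{Definitions and Notations.}
The notation $\tO$ hides factors $\log^{O(1)}n$. ``With high probability'' (w.h.p.) means with probability $1-n^{-C}$ for an arbitrarily large constant $C$. An expected time bound always refers to each individual operation. An edge is \emph{inside} a set if both its endpoints are in the set.

All spanning trees are rooted at a fixed vertex $r$. A \emph{swap} replaces one edge of a spanning tree so that it remains a spanning tree. We keep spanning trees in Euler tour trees~\cite{HK99} and top trees~\cite{AHLT05}. These support, in $\tO(1)$ time, the usual operations: subtree sizes, common ancestors, additions along a path, and searches on a path. A set with at most two tree edges in its boundary is a union of at most three intervals of the Euler tour. For such sets we can compute sizes, test membership, containment and disjointness, and draw a uniformly random vertex in $\tO(1)$ time.

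We use two known results.

\begin{theorem}[Theorem 1.1 of \cite{MPY26}]\label{thm:msf}
A minimum spanning forest of a weighted graph can be maintained under edge insertions and deletions in polylogarithmic worst-case update time. The algorithm is randomized and succeeds w.h.p.\ against an adaptive adversary.
\end{theorem}

We break ties by identifier and subdivide parallel edges. An insertion, deletion or weight change then adds at most one edge to the forest and removes at most one.

\begin{theorem}[\cite{Kar99}]\label{thm:sample}
For every constant $\epsilon>0$ there is a constant $C$ such that the following holds. If $H$ keeps each edge of $G$ independently with probability $p\ge\min\{1,C\log n/\lambda\}$, then w.h.p.\ every cut satisfies $|\bd_HS|\in(1\pm\epsilon)p|\bd_GS|$.
\end{theorem}

\begin{lemma}\label{lem:dom}
Let $T$ be a spanning tree on $V$. Let $N$ keep each edge of a graph $F$ with probability $p$, independently of the other edges and of $T$. W.h.p.\ every cut satisfies
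$|\bd_FS|\le O(p^{-1}\log n)\cdot\max\{|\bd_TS|,|\bd_NS|\}$.
\end{lemma}
\begin{proof}
At most $n^j$ cuts have $|\bd_TS|=j$. If such a cut has $|\bd_FS|\ge Cjp^{-1}\ln n$, a Chernoff bound gives $|\bd_NS|\ge p|\bd_FS|/2$ except with probability $n^{-Cj/8}$. Take a union bound.
\end{proof}

The next lemma is the standard sketching technique of~\cite{AGM12,KKM13}.

\begin{lemma}\label{lem:list}
Let $T$ be a spanning tree under swaps, $F$ an initially empty dynamic graph, and $\ell\ge1$. After $\tO(n\ell)$ preprocessing time we can process an update of $F$ in $\tO(1)$ time and a swap in $\tO(\ell)$ time. Given $S$ with $|\bd_TS|\le2$ and $|\bd_FS|\le\ell$, we can list $\bd_FS$ w.h.p.\ in $\tO(\ell)$ time.
\end{lemma}
\begin{proof}
In each of $O(\log n)$ tables with $2\ell$ cells, assign every edge of $F$ to a random cell. Each vertex stores, per cell, the XOR of the identifiers of its incident edges, and the Euler tour tree aggregates these. The XOR over $S$ cancels the edges inside $S$. W.h.p.\ every edge of $\bd_FS$ is alone in its cell in some table. Read each cell as an identifier and keep it if it names an edge of $\bd_FS$.
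\end{proof}

Given a spanning tree $T$, a \emph{chord} is a pair of vertices. It \emph{covers} the edges on the tree path between them. The \emph{load} of a tree edge is the number of chords that cover it. We prove the following in Section~\ref{sec:load}.

\begin{lemma}\label{lem:load}
Let $T$ be a spanning tree under swaps, with a dynamic multiset of $O(n+m)$ chords. After $\tO(n+m)$ preprocessing time, every update takes $\tO(1)$ expected time. Given a tree path and $c\in\{0,1\}$, we can find in $\tO(1)$ time the first edge of load exactly $c$ on the path and, if $c=1$, the chord covering it.
\end{lemma}

The correct answers of the structures in Theorem~\ref{thm:msf} and Lemmas~\ref{lem:list} and~\ref{lem:load} are determined by their inputs. Hence, as long as they do not fail, their random bits do not influence the operations they later receive. We analyze the execution in which such subroutines never fail, and we cut it off if a conclusion of Lemma~\ref{lem:dom} is violated. W.h.p.\ this is the real execution.

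\section{Beads and Wires}\label{sec:beads}

In this section $B$ is a connected graph and $\bd=\bd_B$. For a bridge $b$, let $V_b$ be the side that does not contain $r$. We call $V_b$ a \emph{pendant set}. Pendant sets are exactly the sets that avoid $r$ and have one boundary edge. Any two are disjoint or nested, and we say that $b'$ is \emph{below} $b$ if $V_{b'}\subsetneq V_b$.

Two non-bridges are \emph{in series} if they are equal or together form the boundary of a cut. We use the following classical facts. Being in series is an equivalence relation, whose classes are the \emph{series classes}. A cycle through one edge of a class contains the whole class. If a class $C$ has at least two edges, then $B-C$ has $|C|$ components, which $C$ joins in a cycle.

\subsection{Beads}

\begin{definition}
A \emph{bead} is a set $Z\not\ni r$ such that $|\bd Z|=2$, the graph $B[Z]$ is connected, and no bridge of $B[Z]$ separates the endpoints in $Z$ of the two boundary edges.
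\end{definition}

Whether a set is a bead, or a pendant set, depends only on the edges incident to it.

\begin{lemma}\label{lem:beads}
Let $Z$ be a bead.
\begin{enumerate}
\item[(a)] If a bridge $b$ of $B$ is inside $Z$, then $V_b\subseteq Z$.
\item[(b)] If one edge of a series class is inside $Z$, then all its edges are.
\item[(c)] The beads are exactly the following sets. A \emph{cycle bead} is a component of $B-C$ that avoids $r$, for a series class $C$. A \emph{bridge bead} is a set $V_b\setminus V_{b'}$, where $b'$ is below $b$ and no bridge lies between them.
\item[(d)] Two cycle beads that intersect are nested.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e$ be a bridge of $B[Z]$. One of its sides in $B[Z]$ meets no edge of $\bd Z$, so that side is a pendant set with boundary $\{e\}$. This proves (a). If only some edges of a class were inside $Z$, they would be bridges of $B[Z]$ and hence of $B$. This proves (b).

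For (c), the two edges of $\bd Z$ are either in series or both bridges. In the first case, (b) shows that no edge of their class is inside $Z$, so $Z$ is a cycle bead. In the second case $Z=V_b\setminus V_{b'}$, and (a) excludes a bridge between $b$ and $b'$. Conversely, let $Z$ have one of the two forms. A bridge of $B[Z]$ separating the two endpoints would belong to $C$ or lie between $b$ and $b'$, which is impossible.

For (d), suppose that the cycle beads $Z_1,Z_2$ intersect and are not nested. Being connected, each has a boundary edge of the other inside it, and by (b) it has both. Then $Z_1\cup Z_2$ has empty boundary, although it avoids $r$.
\end{proof}

\subsection{Good Beads}

\begin{definition}
A \emph{witness} against a bead $Z$ is a bead $Z'\supsetneq Z$ with $|Z'|<2|Z|$, or a pendant set $Z'\supseteq Z$ with $|Z'|<8|Z|$. A bead with no witness is \emph{good}. The \emph{rank} of $Z$ is $\lfloor\log_2|Z|\rfloor$.
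\end{definition}

\begin{lemma}\label{lem:many}
(a) All but at most seven beads of a series class are good. (b) A bridge bead $V_b\setminus V_{b'}$ is good if and only if $|V_{b'}|\ge\frac78|V_b|$.
\end{lemma}
\begin{proof}
(a) Let $Z$ be a bead of the class $C$ that is not among the seven largest. A pendant set containing $Z$ contains every cycle through $C$. Its complement is connected, so it lies in the component of $r$ in $B-C$. Thus the pendant set contains all beads of $C$ and has size at least $8|Z|$.

A bead $Z'\supsetneq Z$ has an edge of $C$ inside it, and hence all of them. Every component of $B-C$ not contained in $Z'$ then has an edge of $\bd Z'$ inside it, and the component of $r$ is such a component. So $Z'$ contains all beads of $C$ but one, and $|Z'|\ge 7|Z|$.

(b) Let $Z=V_b\setminus V_{b'}$. The smallest pendant set containing $Z$ is $V_b$, and it is a witness exactly when the inequality fails. A bead $Z'\supsetneq Z$ has $b$ or $b'$ inside it, so it contains $V_{b'}$. If the inequality holds, then $|Z'|\ge7|Z|$.
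\end{proof}

For a vertex $x$ and a number $s$, the \emph{hulls} of $(x,s)$ are the following sets, when they exist:
\begin{itemize}
\item $Y_1(x,s)$ is the largest pendant set that contains $x$ and has size less than $4s$;
\item $Y_2(x,s)$ is the largest cycle bead that contains $x$ and has size less than $s$;
\item $Y_3(x,s)$ is a bridge bead $V_b\setminus V_{b'}$ that contains $x$, has size less than $s$, and has $|V_b|\ge4s$.
\end{itemize}
The set $Y_3$ is unique. Indeed, every bridge below $b$ whose pendant set contains $x$ is inside $Y_3$. So $b$ is the lowest bridge with $x\in V_b$ and $|V_b|\ge4s$, and $b'$ is the unique bridge directly below $b$ with $|V_{b'}|>|V_b|/2$.

\begin{lemma}\label{lem:hulls}
\begin{enumerate}
\item[(a)] A bead of size less than $s$, or a pendant set of size less than $4s$, that contains $x$ is contained in a hull of $(x,s)$.
\item[(b)] A bead $Z\ni x$ is good if and only if no hull of $(x,2|Z|)$ strictly contains it.
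\item[(c)] A good bead of rank $c$ that contains $x$ is a hull of $(x,2^{c+1})$. Distinct good beads of equal rank are disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Cycle beads lie in $Y_2$ by Lemma~\ref{lem:beads}(d), and pendant sets lie in $Y_1$. A bridge bead lies in $Y_1$ if $|V_b|<4s$, and equals $Y_3$ otherwise. This gives (a). For $s\le2|Z|$, a hull strictly containing $Z$ is a witness. With (a) this gives (b) and the first part of (c).

If $Y_2$ and $Y_3$ both exist, then $Y_2\subseteq Y_3$. Otherwise $b$ or $b'$ would be inside $Y_2$, so $Y_2$ would contain $V_{b'}$, which has more than $3s$ vertices. Hence two good beads of rank $c$ containing $x$ are nested, and therefore equal.
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
Let two connected graphs differ in one edge $uv$, and let $Z$ be a good bead of rank $c$ in exactly one of them. Then $Z$ contains $u$ or $v$, or it lies in a hull of $(u,2^{c+2})$ or $(v,2^{c+2})$ in one of the graphs. There are $O(\log n)$ such sets $Z$.
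\end{lemma}
\begin{proof}
If $u,v\notin Z$, then $Z$ is a bead in both graphs. So it has a witness in one graph that is not a witness in the other. This witness contains $u$ or $v$, and Lemma~\ref{lem:hulls}(a) applies to it with $s=2^{c+2}$. Each hull has fewer than $16\cdot2^c$ vertices. By Lemma~\ref{lem:hulls}(c) there are thus $O(1)$ sets $Z$ of each rank.
\end{proof}

\subsection{Wires}

Fix an edge $e$ and one of its endpoints. At most one good bead contains this endpoint and has $e$ in its boundary. This follows from Lemma~\ref{lem:beads}(c), together with Lemma~\ref{lem:many}(b) when the endpoint is the lower end of a bridge. Therefore a family of good beads, called the \emph{stored} beads, partitions the edges of $B$ into \emph{wires}. A wire is a maximal sequence
\[
W=(e_0,Z_1,e_1,\dots,Z_p,e_p),\qquad p\ge0,
\]
of edges and distinct stored beads with $\bd Z_i=\{e_{i-1},e_i\}$. The partition remains valid after an update whose endpoints lie in no stored bead, even if some stored beads stop being good.

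The edges of a wire are consecutive edges of a series class or consecutive bridges on a path from $r$. We call $e_0$ and $e_p$ the \emph{end edges} of $W$, and $Z_1\cup\dots\cup Z_p$ its \emph{body}. A nonempty body is connected and has boundary $\{e_0,e_p\}$. The same terms apply to contiguous sub-wires. Lemma~\ref{lem:many} immediately gives the following.

\begin{corollary}\label{cor:few}
If all good beads are stored, every series class consists of at most eight wires. If all but $O(\log n)$ are stored, every class consists of $O(\log n)$ wires, and the bridges that separate any given vertex from $r$ lie in $O(\log n)$ wires.
\end{corollary}

\subsection{Maintaining the Wires}

\begin{proposition}\label{prop:wires}
Let $B$ start as a star centered at $r$, stay connected, and have $O(n+m)$ edges. W.h.p.\ we can maintain its good beads, its wires, and $k=O(\log^2n)$ spanning trees $T_1,\dots,T_k$, such that every end edge that is not a bridge is missing from some $T_j$.

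An update takes $\tO(1)$ expected time. It stores or drops $O(\log n)$ beads and causes $\tO(1)$ swaps. No stored bead contains an endpoint of the updated edge at the moment the graph changes. Between these steps we can list, in $\tO(1)$ time, the stored beads containing a given vertex and the wires with a bridge that separates it from $r$.
\end{proposition}

Let $U_0$ be the set of end edges. For $j=1,\dots,k$, let $T_j$ be the minimum spanning tree when the edges of $U_{j-1}$ have weight $1$ and all others have weight $0$. Put $U_j=U_{j-1}\cap T_j$.

\begin{lemma}\label{lem:trees}
(a) If every series class consists of $O(\log n)$ wires, then $U_k$ contains only bridges, for a suitable $k=O(\log^2n)$. (b) Changing $U_0$ by one edge, or inserting or deleting an edge outside $U_0$, causes $O(k^2)$ swaps.
\end{lemma}
\begin{proof}
(a) Let $Y$ contain one edge of $U_{j-1}$ from each series class that meets $U_{j-1}$. Contract all other edges of $B$. The result has no cut of size at most two, so it is a single vertex or has minimum degree at least three. Its spanning trees therefore have at most $2|Y|/3$ edges. Thus some spanning tree of $B$ misses at least $|Y|/3$ edges of $U_{j-1}$, and $T_j$ misses at least as many. This is an $\Omega(1/\log n)$ fraction of the non-bridges in $U_{j-1}$.

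(b) Adding an edge to $U_{j-1}$ causes at most one swap in $T_j$, which removes that edge. So $U_j$ changes by at most one edge. The same bounds hold for inserting an edge of weight $0$, and for the reverses of both operations. By induction $U_j$ changes at most $j$ times, and $T_j$ undergoes at most $j$ swaps.
\end{proof}

We maintain each $T_j$ by Theorem~\ref{thm:msf}, and apply Lemma~\ref{lem:load} to it with the edges of $B\setminus T_j$ as chords. Bridges are the tree edges of load $0$. Wires are kept in balanced trees.

To list the wires with a bridge separating $x$ from $r$, find the first bridge on the tree path from $r$ to $x$. Skip, by binary search, to the last edge of its wire that separates $x$ from $r$, and repeat.

The stored beads of rank $c$ are disjoint. Mark their boundary edges in the Euler tour of $T_1$. Then $x$ lies in such a bead exactly when the last marked step before an occurrence of $x$ enters that bead. So we can list the stored beads containing $x$.

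\begin{lemma}\label{lem:find}
If all but $O(\log n)$ good beads are stored, then the hulls of $(x,s)$, and the good beads containing $x$, can be computed in $\tO(1)$ time.
\end{lemma}
\begin{proof}
Subtree sizes decrease along the tree path from $r$ to $x$. So $Y_1$, and the only candidate $b$ for $Y_3$, are found by a binary search and a load query in $T_1$. If $Y_3$ exists, then $V_{b'}$ contains the median vertex of $V_b$ in Euler order. Thus $b'$ is the first bridge after $b$ on the path to that vertex.

For $Y_2$, do the following in each $T_j$. Find the highest edge $f$ of load $1$ on the path from $r$ to $x$ whose subtree has fewer than $s$ vertices, and its chord $g$. The series class $C$ of $f$ consists of $g$ and the edges of load $1$ that $g$ covers. Search in both directions along the fundamental cycle of $g$, starting at its vertex closest to $x$ in $T_j$. This finds the component $Z_j$ of $B-C$ that contains $x$. It lies in the subtree below $f$, so it is a cycle bead of size less than $s$.

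We claim that $Y_2$ is stored or equals some $Z_j$. If it is not stored, its two boundary edges are end edges. By Lemma~\ref{lem:trees}(a), some $T_j$ misses one of them. The other then has load $1$ in $T_j$, and its subtree is $Y_2$. So $Y_2$ lies in the subtree below the edge $f$ chosen for $T_j$. In particular $f$ is not inside $Y_2$, and by Lemma~\ref{lem:beads}(b) no edge of $C$ is. Hence $Y_2\subseteq Z_j$, and equality holds by maximality.

We thus obtain $Y_2$ as the largest of the sets $Z_j$ and the stored cycle beads of size less than $s$ that contain $x$. The good beads containing $x$ are now given by Lemma~\ref{lem:hulls}(b,c).
\end{proof}

\begin{algo}[Updating the edge $uv$]\label{alg:wires}\leavevmode
\begin{enumerate}
\item For every rank $c$, draw $\Theta(\log n)$ random vertices from each hull of $(u,2^{c+2})$ and $(v,2^{c+2})$.
\item Drop the stored beads that contain $u$ or $v$. Insert or delete the edge.
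\item Repeat Step 1 in the new graph.
\item For $u$, $v$ and every drawn vertex, compute the good beads that contain it.
\item Drop the stored beads that contain one of these vertices and are not good. Then store the computed beads that are missing.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Proposition~\ref{prop:wires}]
The initial star has no beads. By Lemma~\ref{lem:stable}, all but $O(\log n)$ good beads are stored at every step, so Corollary~\ref{cor:few} and Lemma~\ref{lem:find} apply. A bead whose status changes contains $u$ or $v$, or it fills at least $1/16$ of a sampled hull. W.h.p.\ it is therefore examined. At all times the stored beads are all good in the old graph or all good in the new one. So the wires are well defined, and stored beads of equal rank are disjoint. Storing or dropping a bead changes $O(1)$ end edges. Lemmas~\ref{lem:stable}, \ref{lem:trees}(b) and~\ref{lem:load} give the remaining bounds.
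\end{proof}

\section{Cuts Between Two Wires}\label{sec:pairs}

We now consider a dynamic graph $G$ together with a connected dynamic graph $B$ such that, at all times,
\begin{equation}\label{eq:dom}
|\bd_GS|\le\Lambda\,|\bd_BS|\qquad\text{for every cut }S.
\end{equation}
We maintain the wires of $B$, and we apply Lemma~\ref{lem:list} to $G$ and $T_1$. So the at most $2\Lambda$ edges of $G$ that leave a body can be listed in $\tO(\Lambda)$ time. The position of a vertex in a body is found by binary search in $\tO(1)$ time.

Arrays are kept in persistent balanced trees. These support copying, reversal, concatenation, addition on an interval and minimum over an interval in $\tO(1)$ time. We write $[\cdot]$ for the indicator of a condition.

\subsection{The Matrix Minimum}

\begin{lemma}\label{lem:monge}
Let $a_0,\dots,a_p$ and $b_0,\dots,b_q$ be integer arrays, and let $P$ be an initially empty multiset of points in $\{0,\dots,p\}\times\{0,\dots,q\}$. We can insert or delete a point, or add $\pm1$ on an interval of either array, in $\tO(1)$ time, while maintaining the minimum and a minimizer of
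\[
F(i,j)=a_i+b_j-|\{(x,y)\in P:x\le i,\ y\le j\}|.
\]
Initialization takes $\tO(1)$ time.
\end{lemma}
\begin{proof}
For $X\subseteq P$, let $n_X(i)$ count its points with $x\le i$. Fix an integer $\mu\le\min_ia_i$. Call $X$ independent if $n_X(i)\le a_i-\mu$ for all $i$. This defines a laminar matroid. A set is made independent most cheaply by removing its leftmost points. So when $\mu=\min_ia_i$,
\[
|X|-\mathrm{rank}(X)=\max_i\,(n_X(i)-a_i+\mu).
\]
Let $I$ be the greedy basis when the points are scanned by increasing $y$, with a fixed order for ties. Let $P_j$ be the set of points with $y\le j$. Then $\mathrm{rank}(P_j)=|I\cap P_j|$, and hence
\[
\min_iF(i,j)=\mu+b_j-|P_j\setminus I|.
\]
We store the right-hand side as an array indexed by $j$, apart from the offset $\mu$. We also store the array $s_i=a_i-n_I(i)$, and call $i$ \emph{tight} if $s_i=\mu$. The sets $I$ and $P\setminus I$ are kept in search trees ordered by $x$, augmented with their first and last points in scan order.

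To insert $(x,y)$, find the first tight $i\ge x$. If there is none, the point joins $I$. Otherwise it forms a circuit with the points of $I$ whose first coordinate is at most $i$. We add it to $I$ and remove the last point of this circuit in scan order. Deleting a point outside $I$ leaves $I$ unchanged. After deleting a point of $I$, the points that can replace it are those to the right of every tight index. We add the first of them in scan order, if there is one. These are the standard exchange rules for a greedy basis.

Suppose we wish to lower the capacities $a_i-\mu$ by one for all $i\ge x$, and that they stay nonnegative. Insert at $x$ a dummy point that is scanned first. It enters $I$, and the rest of $I$ is the greedy basis for the lowered capacities. So we discard the dummy and lower the capacities. To raise them, do the reverse: raise them, put a dummy into $I$, and delete it by the rule above. Changing $\mu$ is the case $x=0$.

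An interval update of $a$ consists of two suffix updates. We decrease $\mu$ by one before each of them, and afterwards increase it, at most twice, until it equals $\min_ia_i$.

Finally, let $j$ be an optimal column. Since
$a_i-n_{P_j}(i)=s_i+n_{I\setminus P_j}(i)-n_{P_j\setminus I}(i)$,
row $i$ is optimal exactly when it is tight, $n_{I\setminus P_j}(i)=0$, and $n_{P_j\setminus I}(i)=|P_j\setminus I|$. Such a row exists. So the last row satisfying the first two conditions is optimal, and it is found by two searches.
\end{proof}

\subsection{Pair Structures}

Let $W$ be a sub-wire of $B$, read from one of its ends, and let $A_i$ be the union of its first $i$ beads. Its \emph{inner array} records, for each $i$, the number of edges of $\bd_GA_i$ that are inside the body of $W$.

Let $W'$ be a second sub-wire, with sets $A'_j$, whose body is disjoint from that of $W$. Give a bit $\chi(h)$ to each edge $h$ of $G$ that leaves one of the two bodies. The bits are \emph{consistent} with a cut $S$ if each body lies on one side of $S$, and $\chi(h)=1$ exactly when $h\in\bd_GS$.

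\begin{lemma}\label{lem:pair}
Given the two inner arrays and the bits, we can build a \emph{pair structure} in $\tO(\Lambda)$ time. It processes an update of $G$ or a change of one bit in $\tO(1)$ time. It maintains a number $\delta$ and indices such that, whenever the bits are consistent with a cut $S$,
\[
|\bd_GS|+\delta=\min_{i,j}|\bd_G(S\sd A_i\sd A'_j)|,
\]
and the indices attain the minimum.
\end{lemma}
\begin{proof}
We sum the contributions of the edges to $|\bd_G(S\sd A_i\sd A'_j)|-|\bd_GS|$. Edges inside a body contribute its inner array. An edge from the $x$-th bead of $W$ to a vertex outside both bodies contributes $(1-2\chi)[x\le i]$, and symmetrically for $W'$. An edge from the $x$-th bead of $W$ to the $y$-th bead of $W'$ contributes
\[
[x\le i]+[y\le j]-2[x\le i][y\le j]\ \text{ if }\chi=0,\qquad
[x\le i]-[y\le j]-2[x\le i][y>j]\ \text{ if }\chi=1.
\]
Consistent bits agree on all edges of this last kind. We keep two instances of Lemma~\ref{lem:monge}, initialized with copies of the inner arrays. The first treats all edges between the bodies as having bit $0$. The second treats them as having bit $1$ and reverses the index $j$. Each edge causes $O(1)$ operations. We report the instance selected by the bit of any edge between the bodies, or either instance if there is no such edge.
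\end{proof}

\subsection{Cuts Inside a Wire}

\begin{lemma}\label{lem:inside}
We can maintain the inner array of every wire, and a cut of minimum value in $G$ among those whose boundary in $B$ is two edges of one wire. An update of $G$ takes $\tO(1)$ time, and storing or dropping a bead takes $\tO(\Lambda)$ time.
\end{lemma}
\begin{proof}
Keep each wire in a balanced binary tree whose leaves are its edges and whose internal nodes are its beads. A node $Z$ represents a sub-wire made of its children $W,W'$ and the bead $Z$ between them. It stores the inner array of this sub-wire and $|\bd_GZ|$. It also stores a pair structure for $W$ and $W'$, both read away from $Z$, with bits consistent with $Z$. The sets $Z\cup A_i\cup A'_j$ are exactly the cuts with one edge in $W$ and one in $W'$. So the desired minimum is the smallest value $|\bd_GZ|+\delta$ over all nodes, and we keep these values in a heap.

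To create a node, list the edges of $G$ that leave $Z$ or the body of a child. Concatenate copies of the children's inner arrays, add the listed edges that are now inside the body, and build the pair structure. This takes $\tO(\Lambda)$ time. Splitting or joining wires creates $O(\log n)$ nodes. An edge of $G$ affects only the $O(\log n)$ stored beads that contain an endpoint, and their ancestors.
\end{proof}

\section{The Dynamic Algorithm}\label{sec:dynamic}

\begin{proposition}\label{prop:backbone}
Suppose that $G$ is initially empty, $B$ is as in Proposition~\ref{prop:wires}, and \eqref{eq:dom} always holds. After $\tO(n\Lambda+m)$ preprocessing time, we can process an update of $G$ in $\tO(1)$ time and an update of $B$ in $\tO(\Lambda)$ expected time. The algorithm maintains a cut and its exact value in $G$, or reports $\infty$.

Fix a time and a cut $S$ such that $\bd_BS$ is one bridge or two edges in series. With probability at least $1/2-o(1)$, the maintained value is at most $|\bd_GS|$.
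\end{proposition}

Lemma~\ref{lem:inside} covers two edges of the same wire. It remains to cover bridges, and edges in different wires.

\subsection{Our Data Structure}

Toss a fair coin for every edge inserted into $B$. For each tree $T_j$ of Proposition~\ref{prop:wires}, let $K_j$ consist of $T_j$ and the edges of $B$ whose coin shows heads. We describe the structure for one such graph $K=K_j$. The edges of $B\setminus K$ are \emph{hidden}. In a swap we insert into $K$ before we delete, so $K$ stays connected.

The trees do not depend on the coins. By Lemma~\ref{lem:dom}, w.h.p.\ at every step
\[
|\bd_BS|\le\rho\,|\bd_KS|\quad\text{for all cuts }S,\qquad\text{where }\rho=O(\log n).
\]
We apply Proposition~\ref{prop:wires} to $K$ as well, and speak of $K$-wires and $B$-wires. By Lemma~\ref{lem:list}, for a set with at most two boundary edges in $K$, we can list the hidden edges and the edges of $G$ that leave it in $\tO(\Lambda)$ time. Pendant sets in this section refer to $K$.

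\paragraph{Spans.}
A $K$-wire $X=(e_0,Z_1,\dots,Z_p,e_p)$ is \emph{open} if it consists of bridges of $K$, and \emph{closed} otherwise. While restructuring, we also declare some wires closed temporarily. Give the vertices of $Z_i$ the index $i$. If $X$ is open, read it away from $r$, give index $0$ to the vertices outside $V_{e_0}$, and give index $p+1$ to those in $V_{e_p}$.

A hidden edge or an edge of $G$ \emph{spans} $e_i$ if both its endpoints have indices, one at most $i$ and the other greater than $i$. The edges of $X$ that it spans form an interval, called its \emph{span} in $X$. Let $\load(e)$ count the hidden edges that span $e$, and let $\cost(e)$ count the edges of $G$ that span $e$. Two facts follow from the definitions.

\begin{itemize}
\item[(F1)] If $X$ is open, an edge spans $e_i$ exactly when it leaves $V_{e_i}$. If $X$ is closed, an edge that spans $e_i$ leaves $Z_1\cup\dots\cup Z_i$. In both cases $\load(e_i)\le2\rho$, and the edges spanning $e_i$ can be listed in $\tO(\Lambda)$ time.
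\item[(F2)] An edge has a nonempty span in only $O(\log n)$ wires, which can be found in $\tO(1)$ time. Indeed, such a wire has a bead containing an endpoint, or a bridge separating an endpoint from $r$.
\end{itemize}

Closed wires retain the information about edges inside their bodies. This is what allows us to open many bridges at once.

\paragraph{Tracked pairs.}
An edge of $K$ is \emph{marked} if it is an end edge of a $B$-wire. For each hidden edge $g$ and each $K$-wire $X$, order the marked edges in the span of $g$ in $X$ by load, breaking ties by identifier. Let $L(g,X)$ be the first $16$ of them, or all of them if there are fewer. A pair $(f,g)$ is \emph{tracked} if $f\in L(g,X)$ for some $X$. By (F1) and (F2), each edge is in $O(\log n)$ tracked pairs.

Suppose that $(f,g)$ is tracked, and that $f$ and $g$ are end edges of distinct $B$-wires with disjoint bodies. Then we keep a pair structure for these two wires, read from $f$ and from $g$. The bit of an edge of $G$ is $1$ if and only if it spans $f$. Let $\delta(f)$ be the smallest value of a pair structure with first entry $f$.

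Each $K$-wire is kept in a balanced tree with interval additions and interval minima for three keys:
\begin{itemize}
\item $\cost(e)$;
\item the load and identifier of $e$, if $e$ is marked;
\item the pair $(\load(e),\cost(e)+\delta(e))$, if $\delta(e)$ is defined.
\end{itemize}
Pairs are ordered lexicographically. In the third key the load is at least $1$.

\begin{algo}[Output]\label{alg:output}
Using a heap, report the smallest of the following values, over all graphs $K_j$:
\begin{enumerate}
\item the value from Lemma~\ref{lem:inside};
\item the minimum of $\cost(e)$ in each open wire;
\item the minimum of $\cost(f)+\delta(f)$ in each open wire, over the edges $f$ of load $1$ for which $\delta(f)$ is defined.
\end{enumerate}
\end{algo}

\subsection{Correctness}

\begin{lemma}\label{lem:sound}
Every value in Algorithm~\ref{alg:output} is the value in $G$ of a known cut. A pair structure used in item 3 yields the minimum over all cuts whose boundary in $B$ has one edge in each of its two wires.
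\end{lemma}
\begin{proof}
Item 1 is Lemma~\ref{lem:inside}, and item 2 follows from (F1). In item 3, let $(f,g)$ be the tracked pair. Since $f$ has load $1$ in an open wire, $\bd_BV_f=\{f,g\}$. So $f$ and $g$ are in series in $B$. The bodies of their $B$-wires are connected, and neither has $f$ or $g$ inside it. Hence each body lies on one side of $V_f$, and by (F1) the bits are consistent with $V_f$. The boundary of $V_f\sd A_i\sd A'_{i'}$ in $B$ consists of edge number $i$ of the first wire and edge number $i'$ of the second. Now apply Lemma~\ref{lem:pair}.
\end{proof}

\begin{lemma}\label{lem:complete}
If $\bd_BS$ is one bridge or two edges in series, then with probability at least $1/2$ some value in Algorithm~\ref{alg:output} is at most $|\bd_GS|$.
\end{lemma}
\begin{proof}
A bridge of $B$ is a bridge of every $K_j$ and is covered by item 2. Two edges of one $B$-wire are covered by item 1. Otherwise the edges lie in distinct wires of one series class, and these have disjoint bodies. Choose end edges $f$ and $g$ of the two wires, and a tree $T_j$ that misses $g$. These choices do not depend on the coins, so $g$ is hidden in $K_j$ with probability $1/2$.

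In that case $f$ is a bridge of $K_j$ of load $1$, spanned by $g$. Every edge in the span of $g$ has load at least $1$. Those of load exactly $1$ in the wire of $f$ are in series with $g$ in $B$. By Corollary~\ref{cor:few}, at most $16$ of them are marked. So $(f,g)$ is tracked and has a pair structure, and Lemma~\ref{lem:sound} finishes the proof.
\end{proof}

\subsection{Running Time Analysis}

\begin{lemma}\label{lem:gupdate}
An update of $G$, or the recomputation of all bits of one edge of $G$, takes $\tO(1)$ time.
\end{lemma}
\begin{proof}
We update the sketches and the structure of Lemma~\ref{lem:inside}. By (F2), we adjust the costs with $O(\log n)$ interval additions for each $K_j$. The endpoints of the edge lie in the bodies of $O(\log n)$ $B$-wires. Each of these has at most two end edges, and so takes part in $\tO(1)$ pair structures. We update those structures and the keys that depend on them.
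\end{proof}

\begin{lemma}\label{lem:bupdate}
An update of $B$ takes $\tO(\Lambda)$ expected time.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:wires}, the update splits or joins $O(\log n)$ $B$-wires. It also causes $\tO(1)$ swaps, changes of marks, updates of hidden edges, and updates of the graphs $K_j$. We first bring the spans and tracked pairs up to date, and repair the pair structures at the end.

Consider an update $uv$ of $K$, executed by Algorithm~\ref{alg:wires}. Before we split or join $K$-wires, we close them. Afterwards we open the resulting wires if they consist of bridges. When the graph changes, no stored bead contains $u$ or $v$. The bridges that appear or disappear are those separating $u$ from $v$. They form $O(\log n)$ whole wires, which we close before an insertion or open after a deletion. All other bridges keep their pendant sets.

So there are $\tO(1)$ steps in total, of four kinds.
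\begin{enumerate}
\item[(i)] A wire is opened or closed. This affects only the edges that span $e_0$ or $e_p$ in the open state.
\item[(ii)] A closed wire is split at a bead $Z$, or two are joined at $Z$. This affects only the edges that leave $Z$ or the body of one of the two parts. Once their spans are removed, the balanced trees can be split or joined without changing any key.
\item[(iii)] A hidden edge appears or disappears. By (F2) this affects $O(\log n)$ spans.
\item[(iv)] A mark changes.
\end{enumerate}
Each step adds or removes $O(\log n)$ spans of hidden edges and $\tO(\Lambda)$ spans of edges of $G$. We list them and perform the interval additions in $\tO(\Lambda)$ time.

The list $L(g,X)$ depends only on the marks and the differences of loads within the span of $g$. Adding a constant on an interval that contains this span, or is disjoint from it, has no effect. So the list can change only if the span itself is added or removed, contains an edge whose mark changes, or contains an end of a span that is added or removed. By (F1) there are $\tO(1)$ such lists per step, and we find them in $\tO(\Lambda)$ time. Each is recomputed by $O(1)$ interval minima.

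At the end we discard, and rebuild where required, the pair structures whose tracked pair or whose $B$-wires were affected. There are $\tO(1)$ of these, and each costs $\tO(\Lambda)$. In the other pair structures, a bit can change only for an edge of $G$ that had a span added or removed. We apply Lemma~\ref{lem:gupdate} to these $\tO(\Lambda)$ edges.
\end{proof}

Initially there are no beads, no hidden edges and no edges of $G$. Preprocessing therefore consists of setting up $\tO(1)$ instances of the structures of Section~\ref{sec:prelim}. This completes the proof of Proposition~\ref{prop:backbone}.

\section{The Algorithm for All Values of the Minimum Cut}\label{sec:master}

Since $\lambda\le2m/n$, we use the powers of two $\sigma$ with $1\le\sigma\le2m/n$ as guesses. Let $R$ be the star on $V$ centered at $r$.

\begin{algo}[Instance $\sigma$]\label{alg:instance}
Put each inserted edge of $G$ into $H$ with probability $\min\{1,C\log n/\sigma\}$. Independently, put it into $N$ with probability $1/(4\sigma)$. Maintain $t=\Theta(\log^2n)$ spanning trees $T^1,\dots,T^t$ of $H\cup R$, as follows. The tree $T^i$ is the minimum spanning tree when an edge of $H$ weighs the number of earlier trees that contain it, and the edges of $R$ are heavier than all others. Let $B^i$ be the disjoint union of $T^i$ and $N$. Run Proposition~\ref{prop:backbone} on $G$ and each $B^i$, with $\Lambda=\Theta(\sigma\log n)$.
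\end{algo}

A swap in $T^i$ is passed to $B^i$ as an insertion followed by a deletion. The trees are independent of $N$. So Lemma~\ref{lem:dom} gives \eqref{eq:dom} w.h.p.\ at every step, whether or not the guess is right. The one edge by which $N$ may lag behind $G$ is absorbed in the constant.

\begin{lemma}\label{lem:exptime}
Instance $\sigma$ takes $\tO(1)$ expected time for each update.
\end{lemma}
\begin{proof}
An update of $H$ causes $O(t^2)$ swaps~\cite{TK00}. We recall why, for the insertion of an edge $e$; deletion is the reverse. We claim that, for every $i$, no other edge of $H$ lies in more of the first $i$ trees than before. By induction it suffices to consider an edge whose weight for $T^i$ is unchanged and that was not in $T^i$. Its endpoints were joined by lighter edges. These are still lighter, so it stays out of $T^i$. The number of edges of $H$ per tree does not decrease. Hence the total decrease in the weights for $T^{i+1}$ is at most the weight of $e$, which is at most $i$.

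An update of $G$ thus causes $\tO(1)$ updates of the backbones, and it causes any at all with probability $\tO(1/\sigma)$. Conditioned on $H$ and $N$, each costs $\tO(\sigma)$ in expectation.
\end{proof}

\begin{lemma}\label{lem:success}
Fix a time at which $\sigma\le\lambda<2\sigma$. With probability at least $1/40$, instance $\sigma$ reports a minimum cut.
\end{lemma}
\begin{proof}
Let $S$ be a minimum cut of $G$, let $\lambda_H$ be the minimum cut size of $H$, and put $\eta=1/20$. By Theorem~\ref{thm:sample}, w.h.p.\ $1\le\lambda_H=O(\log n)$ and $|\bd_HS|\le\frac{1+\eta}{1-\eta}\lambda_H$. In particular the trees use no edge of $R$.

We first repeat the standard argument that some tree crosses $S$ at most twice~\cite{Kar00,TK00}. Give an edge that lies in $w$ earlier trees the length $(1+\eta)^w$. Each $T^i$ is a minimum spanning tree for these lengths. Doubling every edge of $H$ gives a graph with $\lambda_H$ edge-disjoint spanning trees~\cite{NW61}. So $T^i$ has at most a $2/\lambda_H$ fraction of the total length, and adding it multiplies the total by at most $1+2\eta/\lambda_H$. An edge that lies in $w$ of the $t$ trees therefore satisfies $(1+\eta)^w\le m\,e^{2\eta t/\lambda_H}$. For $t\ge\eta^{-2}\lambda_H\ln m$, this gives $w/t\le(2+\eta)(1+\eta)/\lambda_H$. The average of $|\bd_{T^i}S|$ is thus less than $2.4$. Fix $i$ with $|\bd_{T^i}S|\le2$.

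With probability at least $1-\lambda/(4\sigma)\ge1/2$, the sample $N$ misses $\bd_GS$, and then $\bd_{B^i}S=\bd_{T^i}S$. If this is a single edge, it is a bridge of $B^i$.

Otherwise let $F,F'$ be the subtrees below the two edges, so that $\bd_GS=\bd_GF\sd\bd_GF'$. Both $\bd_GF$ and $\bd_GF'$ have at least $\lambda$ edges. So they share at least $\lambda/2$ edges, none of which is in $\bd_GS$. Independently, with probability at least $1-e^{-1/8}$, the sample contains a shared edge. Then neither tree edge is a bridge of $B^i$, and they are in series.

By Proposition~\ref{prop:backbone}, the success probability is at least $\frac14(1-e^{-1/8})-o(1)>1/40$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A \emph{copy} consists of one instance for each $\sigma$. We run $\Theta(\log n)$ independent copies. As $n\sigma\le2m$, a copy can be set up, and the initial edges inserted, in $\tO(n+m)$ expected time. Its expected work for each update is at most some $\alpha=\tO(1)$.

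Following~\cite{BFH21}, each copy has a queue of pending updates and receives exactly $\beta=\Theta(\alpha\log n)$ steps of computation per update. If the copy is behind at a given time, then for some $\ell$ the last $\ell$ updates require more than $\ell\beta$ work. So for some power of two $\ell'$, the last $\ell'$ updates require more than $\ell'\beta/2$ work. By Markov's inequality this has probability at most $2\alpha/\beta$ for each of the $O(\log n)$ values of $\ell'$. Choose $\beta$ so that a copy is behind with probability at most $1/100$.

We also maintain a spanning forest of $G$ by Theorem~\ref{thm:msf}, and answer $0$ if $G$ is disconnected. Otherwise we report the smallest value among the copies that are not behind. W.h.p.\ all these are values of actual cuts. Each copy is up to date and reports a minimum cut with probability at least $1/40-1/100$. So w.h.p.\ the answer is $\lambda$ at all times. The time per update is $\tO(1)$ by construction.

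The reported cut is given by at most two edges of a backbone, or by a tree of the spanning forest. Its smaller side is therefore a union of $O(1)$ Euler tour intervals and can be listed in $\tO(|S|)$ time.

Finally, fix the random bits of an adversary that sees the reported sizes. As long as these sizes are correct, it produces the same update sequence as it would from the true values of $\lambda$. That sequence does not depend on our random bits, and the analysis above applies to it.
\end{proof}

\section{The Load Structure}\label{sec:load}

It remains to prove Lemma~\ref{lem:load}. Adding one along the path of every chord is not enough, because a swap can reroute almost all chords. Instead we \emph{draw} each chord on part of its path. The drawings will be such that a swap disturbs few of them, and such that every tree edge satisfies
\begin{equation}\label{eq:faithful}
\text{all chords covering it are drawn on it, or at least two are.}
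\end{equation}

\subsection{One Level}

\begin{lemma}\label{lem:block}
Given $s$ chords, we can build a \emph{block} in $\tO(s+1)$ time. It declares at most $s/4+O(1)$ of the chords \emph{active} and the rest \emph{passive}. It draws each passive chord on at most two subpaths of its tree path. It processes a chord deletion or a swap in $\tO(1)$ time, by making $O(1)$ further chords active. Active chords stay active, and the drawings of passive chords do not change. At all times:
\begin{quote}
If a passive chord covers a tree edge $f$ and is not drawn on $f$, then at least two active chords cover $f$.
\end{quote}
\end{lemma}

\paragraph{Construction.}
Let $z$ be a large constant. Let $\Sigma$ be the subtree formed by $r$ and the vertices whose subtrees contain more than $z$ chord endpoints, counted with multiplicity. It has $O(s/z+1)$ leaves. The components of $T-\Sigma$ are called \emph{twigs}, and each contains at most $z$ endpoints. Every endpoint \emph{projects} to its nearest vertex in $\Sigma$.

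Declare $r$ and the leaves and branching vertices of $\Sigma$ to be \emph{hubs}. The hubs divide $\Sigma$ into paths, called \emph{segments}. Greedily add $O(s/z)$ more hubs so that at most $z$ endpoints project to the interior of each segment. A \emph{site} is a hub or the interior of a segment. There are $O(s/z+1)$ sites, and each endpoint belongs to the site to which it projects. All of this is computed in $\tO(s+1)$ time from the compressed tree spanned by $r$ and the endpoints.

A passive chord whose endpoints belong to one site is drawn on its whole path. We call the other chords \emph{long}. A passive long chord is drawn on the paths from its two endpoints to their projections.

Color the segments greedily with eight colors, so that at most $s/8$ long chords join two segments of the same color. Hubs get no color. These chords are \emph{released}: they become active and take no further part in the block.

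For each segment, list the remaining long chords that have an endpoint in its site, in the order of their projections along it. For a chord in this list, that endpoint is its \emph{near end}, and the other is its \emph{far end}.

For each color $a$, define a graph $Q_a$ on the sites that do not have color $a$. Its edges, called \emph{links}, are of two kinds.
\begin{enumerate}
\item A long chord with no endpoint in a site of color $a$ links the sites of its endpoints.
\item Two consecutive chords in the list of a segment of color $a$ link the sites of their far ends.
\end{enumerate}
Each chord takes part in at most two links of $Q_a$. The \emph{certificate} of $Q_a$ is the union of four forests, each a minimum spanning forest of $Q_a$ without the earlier forests. Here the links have fixed distinct weights.

We make the following chords active:
\begin{itemize}
\item the first two and the last two chords of every list;
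\item the chord of every certificate link of the first kind;
\item the two chords before and the two chords after every certificate link of the second kind, in its list.
\end{itemize}
In total $s/8+O(s/z+1)$ chords are active. This is at most $s/4+O(1)$ for large $z$.

\paragraph{Handling updates.}
A chord that is deleted or released is removed from its lists. This changes $O(1)$ links, and hence $O(1)$ certificate links. We activate the $O(1)$ chords that the rules above now require. The forests of all blocks are kept in disjoint parts of one instance of Theorem~\ref{thm:msf}.

Before a swap, we declare \emph{dead} the segment containing the removed edge, if there is one. We also declare dead every twig containing an endpoint of the removed or the added edge. We release the at most $4z$ chords that have an endpoint in these twigs or in the site of this segment.

A live segment is thus still a tree path. A live twig is still a full subtree, attached by its original edge. It follows that each passive drawing is still part of the chord's path, and that it avoids the removed edge. To locate the affected parts in $\tO(1)$ time, we label the edges of each live segment by a path update, and mark the attaching edge of each live twig that contains an endpoint.

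\begin{proof}[Proof of Lemma~\ref{lem:block}]
Only the displayed property remains. Let a passive chord $h$ cover $f$ without being drawn on it. Then $h$ is long. Moreover, $f$ neither lies in nor attaches a live twig, since there every passive chord covering $f$ is drawn on $f$. So every endpoint of an unreleased chord is on the same side of $f$ as its projection.

Let $a$ be the color of the live segment containing $f$, or any color if there is no such segment. Every hub, and every live segment of another color, lies on one side of $f$. Call a link of $Q_a$ \emph{cut} if its two sites lie on different sides.

A cut link of the first kind is a chord that covers $f$. For a cut link of the second kind, one of its two chords covers $f$, provided their near ends are on the same side. At most one link of $Q_a$ has its near ends on different sides, namely the one that straddles $f$ in the list of the segment containing $f$.

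Suppose first that some cut link is not in the certificate. Its sites are connected in each of the four forests, so the certificate has four cut links. At least three of them have a chord that covers $f$. These chords are active. Each takes part in at most two links, so there are at least two of them.

Now suppose that all cut links are in the certificate. Then $h$ is not a link of the first kind, as it would be cut and therefore active. So $h$ is in the list of a segment of color $a$. Follow this list from $h$, in the direction away from $f$ if $f$ lies on this segment. Stop just before the first cut link, or at the end of the list. All chords visited have their near ends on the same side as the near end of $h$, and their far ends on the same side as the far end of $h$. So they all cover $f$. The two chords preceding the stopping point are active. Since $h$ is passive, both of them were visited after $h$, and they cover $f$.
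\end{proof}

\subsection{The Hierarchy}

\begin{proof}[Proof of Lemma~\ref{lem:load}]
Choose $L=O(\log n)$ so that there are never more than $2^L$ chords. We maintain sets $J_0\supseteq J_1\supseteq\dots\supseteq J_L$, where $J_0$ is the set of all chords. For $i<L$, block $i$ is built from $J_i$. The set $J_{i+1}$ consists of its active chords and of the chords that have entered $J_i$ since it was built. Thus $J_i\setminus J_{i+1}$ is the set of passive chords of block $i$, and that block draws them. The chords of $J_L$ are drawn in full.

A new chord enters all the sets. A chord activated by block $i$ enters $J_{i+1},\dots,J_L$ and causes no work in the later blocks. A deleted chord is removed everywhere. For a swap, we let every block process it, erase the drawings of $J_L$, change the tree, and draw $J_L$ again. So every update adds $O(L)$ chords to each set.

A counter starts at a uniformly random value modulo $2^L$ and increases with every update. Whenever it is divisible by $2^{L-i}$, we rebuild blocks $i,i+1,\dots,L-1$ in this order. Let $s_i$ be the largest size that $J_i$ ever has. Then $s_0\le2^L$ and
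\[
s_{i+1}\le s_i/4+O(L\,2^{L-i}),
\]
so $s_i=O(L\,2^{L-i})$. In particular $|J_L|=O(L)$. Discarding and rebuilding block $i$ takes $\tO(2^{L-i})$ time, and happens at any given update with probability $2^{i-L}$. Hence every update takes $\tO(1)$ expected time.

We prove \eqref{eq:faithful} for the chords of $J_i$ by downward induction on $i$. It is trivial for $J_L$. If two chords of $J_{i+1}$ are drawn on $f$, there is nothing to show. Otherwise all chords of $J_{i+1}$ that cover $f$ are drawn on it, and there is at most one. By Lemma~\ref{lem:block}, every passive chord of block $i$ that covers $f$ is then drawn on $f$.

Consequently a tree edge has load $c\in\{0,1\}$ exactly when $c$ chords are drawn on it. In a top tree we keep the number of chords drawn on each edge, and the XOR of their identifiers. Each cluster stores the two smallest distinct counts on its path. Since counts are nonnegative, this suffices to find the first edge with count $0$ or $1$ on a given path. For count $1$, the XOR identifies the chord.
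\end{proof}

\end{document}
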